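# Maximum likelihood estimation of the spectral density of a stationary determinantal point process

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a stationary determinantal point process on $\mathbb R^d$ with spectral density $\varphi$, and suppose that one realization is observed in a growing window. The likelihood of such data has been known since 1975, but the large sample behaviour of its maximizer, consistency included, has remained open. We prove that the maximum likelihood estimator is strongly consistent, in parametric models and over nonparametric classes. We then prove local asymptotic normality at every $\varphi$, with no assumption on the decay of the kernel. In regular parametric models the estimator is therefore asymptotically normal and efficient, and the Wilks and Bernstein–von Mises theorems hold. The results apply in every dimension to the Gaussian, Whittle–Matérn, Cauchy and power exponential families, with all parameters unknown. The proofs rest on the monotonicity of the map from a spectral density to its Toeplitz operator, which Rousseau and Liseo used to handle the exact likelihood of long memory Gaussian series.

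## 1 Introduction

Let $X$ be a simple point process on $\mathbb R^d$. It is a stationary determinantal point process (DPP) if its correlation functions are $\det[K(x_i-x_j)]_{i,j}$, where
$$K(z)=\int \varphi(\xi)e^{2\pi i\xi\cdot z}\,d\xi .$$
The integrable function $\varphi$ is the spectral density and $\rho=\int\varphi$ is the intensity. The process exists exactly when $0\le\varphi\le1$ [11, 19].

Lavancier, Møller and Rubak [8] made these processes a standard model for repulsive point patterns. One of their attractions is an explicit likelihood, and likelihood methods were recommended in [8] on the basis of simulations. The available theory concerns other estimators. Minimum contrast is studied in [2], and estimating functions in [9, 14]. Poinas and Lavancier [15] derived an approximation to the likelihood and justified it for processes on a lattice. They left open the continuous case, as well as the consistency of the maximizer of either the exact or the approximate likelihood. The results of [1, 3] concern many independent copies of a finite process. For one realization in a growing window, we know of no general result on consistency, limit distributions or efficiency of maximum likelihood.

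The difficulty is that the log-likelihood contains the log-determinant of a random matrix whose size grows with the window. Nearby points make this matrix almost singular, so entrywise approximations are of little use.

Rousseau and Liseo [17] faced a related difficulty with long memory Gaussian series, whose covariance matrices are ill conditioned and for which Whittle's approximation fails at low frequencies. They kept the exact likelihood and used the fact that an inequality between spectral densities gives an inequality between Toeplitz matrices. In particular, they ran the testing argument of [4] on nets that dominate the model from above.

We carry this idea over to point processes. Dominating nets give consistency. An infinitesimal form of the same inequality shows that adding a point changes the score by a bounded amount, however close that point is to the others. Concentration and negative association can then be applied to the score itself. We obtain the following.

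i) The maximum likelihood estimator is strongly consistent. For positive spectral densities bounded away from one, the approximation of [15] is uniformly valid on $\mathbb R^d$ and its maximizer is consistent too.

ii) The Fisher information per unit volume converges, and the experiment is locally asymptotically normal at every spectral density. No mixing rate is required.

iii) In regular parametric models, maximum likelihood is asymptotically normal and efficient, and likelihood ratio tests and posterior distributions have their classical limits.

Section 2 fixes the notation and treats consistency, first in general and then for the standard families. Section 3 does the same for limit distributions. Section 4 describes what remains open. The lemmas and the proofs of the theorems of Section 2 are in the appendices.

## 2 Consistency results

Let $\mathcal F$ be the set of even integrable functions $\varphi:\mathbb R^d\to[0,1]$ with $\int\varphi>0$, and let $P_\varphi$ be the law of the corresponding DPP. The true spectral density is $\varphi_0\in\mathcal F$, with law $P_0$, kernel $K_0$ and intensity $\rho_0$.

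A *window* is a nonempty bounded open set whose boundary has Lebesgue measure zero. We fix a window $W_1$ and observe $X_n=X\cap W_n$, where $W_n=nW_1$. We write $N=|W_n|$ for its volume. The letters $c,C$ denote positive constants that may change from line to line.

For an even real $g\in L^1$, put $K_g(z)=\int g(\xi)e^{2\pi i\xi\cdot z}d\xi$. Let $T_W(g)$ be the operator on $L^2(W)$ with kernel $K_g(x-y)$. Since $\langle f,T_W(g)f\rangle=\int g|\hat f|^2$,
$$g\le h\ \Longrightarrow\ T_W(g)\preceq T_W(h),\qquad\qquad \operatorname{tr}T_W(g)=|W|\int g. \tag{2.1}$$
In particular, the trace norm of $T_W(g)$ is at most $|W|\,\|g\|_1$.

For $\varphi\in\mathcal F$ let $T=T_W(\varphi)$ and $L=T(I-T)^{-1}$. By Lemma 2, $L$ is well defined and has a continuous kernel. For a finite set $\mathbf x\subset W$ write $\#\mathbf x$ for its cardinality and $L[\mathbf x]=(L(x,y))_{x,y\in\mathbf x}$. The density of $X\cap W$ with respect to $\sum_j dx_1\cdots dx_j/j!$ is [11, 18]
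$$p^W_\varphi(\mathbf x)=\det(I-T)\,\det L[\mathbf x]. \tag{2.2}$$
The log-likelihood is $\ell_n(\varphi)=\log p^{W_n}_\varphi(X_n)$.

A function $F$ of finite configurations is *$\beta$-Lipschitz* if adding one point changes it by at most $\beta$. Finally, let $C_m=(0,m)^d$, and let $B_1,\dots,B_{a_n}$ be the translates of $C_m$ by $m\mathbb Z^d$ that lie in $W_n$. For fixed $m$ we have $a_nm^d/N\to1$.

### 2.1 The main result

**Theorem 2.1.** *Let $\mathcal A\subset\mathcal F$ satisfy the following conditions.*

*i) For every $\eta>0$ there is a finite set $\{\psi_i\}\subset\mathcal F$ such that each $\varphi\in\mathcal A$ satisfies $\varphi\le\psi_i$ and $\|\psi_i-\varphi\|_1\le\eta$ for some $i$.*

*ii) $P_\varphi\ne P_0$ for every $\varphi$ in the $L^1$ closure of $\mathcal A$.*

*Then there is $c>0$ such that, $P_0$-almost surely, for all large $n$,*
$$\sup_{\varphi\in\mathcal A}\ell_n(\varphi)\le \ell_n(\varphi_0)-cN .$$

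*Proof.* See Appendix B. ∎

Condition i) is the counterpart of the net condition in [17]. It involves no smoothness, and it allows the spectral densities to reach both 0 and 1.

### 2.2 Consistency of exact and approximate estimates

For a parametric model $\{\varphi_\theta:\theta\in\Theta\}\subset\mathcal F$ with $\varphi_0=\varphi_{\theta_0}$, we write $\ell_n(\theta)$, $P_\theta$ and $K_\theta$, and we assume:

**(H1)** $\Theta\subset\mathbb R^k$ is compact, and $\int\sup_{|\theta'-\theta|\le s}|\varphi_{\theta'}-\varphi_\theta|\to0$ as $s\to0$, for each $\theta\in\Theta$.

**(H2)** $P_\theta\neq P_0$ for $\theta\ne\theta_0$.

Under (H1), $\ell_n$ is continuous on $\Theta$ by Lemma 2, so a maximum likelihood estimator $\hat\theta_n$ exists.

**Corollary 1.** *(a) Under (H1) and (H2), $\hat\theta_n\to\theta_0$ almost surely. The same is true of any estimator whose log-likelihood is almost surely at least $\ell_n(\theta_0)-o(N)$.*

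*(b) Let $\mathcal M\ni\varphi_0$ satisfy condition i), and suppose that $K_0$ has no zero. If $\hat\varphi_n\in\mathcal M$ and $\ell_n(\hat\varphi_n)\ge\sup_{\mathcal M}\ell_n-o(N)$, then $\|\hat\varphi_n-\varphi_0\|_1\to0$ almost surely.*

*Proof.* (a) The set $\{\varphi_\theta:|\theta-\theta_0|\ge\varepsilon\}$ is compact in $L^1$, so (H2) gives ii). The suprema of $\varphi_\theta$ over finitely many small balls give the nets in i).

(b) If $P_\varphi=P_0$, the first two correlation functions give $K_\varphi(0)=K_0(0)$ and $K_\varphi^2=K_0^2$. By continuity $K_\varphi=K_0$. Hence the theorem applies to $\{\varphi\in\mathcal M:\|\varphi-\varphi_0\|_1\ge\varepsilon\}$. ∎

Part (b) covers, for instance, all radially nonincreasing spectral densities lying below a fixed element of $\mathcal F$. The nets consist of radial step functions on a large ball, continued by the envelope outside it.

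The approximation proposed in [15] is
$$\tilde\ell_n(\varphi)=N\int\log(1-\varphi)+\log\det\tilde L[X_n],\qquad \tilde L=T_{W_n}\Big(\frac{\varphi}{1-\varphi}\Big).$$

**Theorem 2.2.** *Let $\mathcal M\subset\mathcal F$ be compact in $L^1$. Suppose that its elements are bounded above by some $1-\delta<1$, and that on each ball they are bounded below by a common positive constant. Then, for any $\varphi_0\in\mathcal F$,*
$$N^{-1}\sup_{\varphi\in\mathcal M}|\tilde\ell_n(\varphi)-\ell_n(\varphi)|\to0\qquad P_0\text{-almost surely}.$$

*Proof.* See Appendix C. ∎

If such a model also satisfies (H1) and (H2), Corollary 1(a) shows that the maximizer of $\tilde\ell_n$ is strongly consistent.

### 2.3 The standard families

Up to a rescaling of the range $\alpha$, the families of [8] have the form
$$\varphi_\theta(\xi)=\tau\, g_\nu(\alpha|\xi|),\qquad \theta=(\tau,\alpha,\nu)\in(0,1]\times(0,\infty)^2,$$
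with $g_\nu$ as follows.

| Family | $g_\nu(t)$ |
|---|---|
| Power exponential (Gaussian if $\nu=2$) | $e^{-t^\nu}$ |
| Whittle–Matérn | $(1+t^2)^{-\nu-d/2}$ |
| Cauchy | $\Gamma(\nu)^{-1}\int_0^\infty s^{\nu-1}e^{-s-t^2/s}\,ds$ |

In the Cauchy case $K_\theta(z)=\rho(1+\pi^2|z|^2/\alpha^2)^{-\nu-d/2}$. Replacing $\tau$ by $\rho$ is a smooth change of parameter. We also consider the Bessel family $\varphi_\theta=\tau\mathbf 1\{\alpha|\xi|\le1\}$.

Let $\Theta$ be any compact set of parameters, which may include the most repulsive case $\tau=1$. Condition (H1) holds by dominated convergence.

For (H2), suppose $P_\theta=P_0$, so that $K_\theta^2=K_0^2$. The Whittle–Matérn and Cauchy kernels, and the power exponential kernels with $\nu\le2$, are mixtures of Gaussian functions and so have no zero. The remaining kernels are real analytic. If one of the two kernels has no zero, they coincide by continuity. If both are analytic, they coincide because they agree near the origin. Hence $\theta=\theta_0$.

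Maximum likelihood is therefore strongly consistent in all four families. In the first three, Theorem 2.2 also applies when $\tau<1$ on $\Theta$.

## 3 Rates of convergence and efficiency

For $\varphi\in\mathcal F$ put
$$v_\varphi=\varphi(1-\varphi),\qquad \chi(\varphi)=2\arcsin\sqrt\varphi\in L^2 .$$
The inverse map $\chi\mapsto\sin^2(\chi/2)$ is continuously differentiable from $L^2$ to $L^1$, because the scalar function has a bounded second derivative. Its derivative at $\chi(\varphi)$ is multiplication by $\sqrt{v_\varphi}$.

Let $\mathcal H_\varphi$ be the space of even real functions in $L^2(v_\varphi\,d\xi)$. For $b\in\mathcal H_\varphi$ we have $bv_\varphi\in L^1$. The *score* $S_W^\varphi(b)$ is the derivative of $\log p^W_\varphi(\mathbf x)$ with respect to $\varphi$ in the direction $bv_\varphi$. It exists by Lemma 2 and is linear in $b$. At $\varphi_0$ we write simply $v$, $\mathcal H$ and $S_W(b)$, and we put $S_n(b)=S_{W_n}(b)$.

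### 3.1 Main results

The first theorem holds at every spectral density.

**Theorem 3.1.** *Let $\varphi_0\in\mathcal F$ and $b\in\mathcal H$.*

*(i) The limit $\mathcal I(b)=\lim N^{-1}E_0S_n(b)^2$ exists and does not depend on $W_1$. It satisfies $\mathcal I(b)\le\int b^2v$, and it is positive unless $K_0K_{bv}\equiv0$.*

*(ii) Under $P_0$, $N^{-1/2}S_n(b)$ converges in law to $\mathcal N(0,\mathcal I(b))$.*

*(iii) If $\varphi_n\in\mathcal F$ and $\sqrt N\{\chi(\varphi_n)-\chi(\varphi_0)\}\to b\sqrt v$ in $L^2$, then*
$$\ell_n(\varphi_n)-\ell_n(\varphi_0)=N^{-1/2}S_n(b)-\tfrac12\mathcal I(b)+o_{P_0}(1).$$

*Proof.* In the first two steps we assume $|b|\le\beta$ and drop $b$ from the notation. Put
$$J(W)=E_0S_W^2,\qquad \kappa(W)=\int_W\int_{W^c}K_0(x-y)^2\,dy\,dx .$$
Since $K_0\in L^2$, dominated convergence gives
$$\kappa(nW)=n^d\int K_0(z)^2\,|W\setminus(W+z/n)|\,dz=o(n^d). \tag{3.1}$$

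*Step 1: convergence of the information.* Let $A_1,\dots,A_l$ be disjoint windows contained in a window $W$. By Lemma 4(a), $E_0[S_WS_{A_j}]=J(A_j)$. Each $S_{A_j}$ is $\beta$-Lipschitz by Lemma 3, so Lemma 1(b) bounds the covariances between them. Expanding the square, we get
$$0\le E_0\Big(S_W-\sum_jS_{A_j}\Big)^2\le J(W)-\sum_jJ(A_j)+\beta^2\sum_j\kappa(A_j). \tag{3.2}$$

Let $i_m=J(C_m)/m^d$, $\kappa_m=\kappa(C_m)/m^d$ and $\mathcal I=\limsup i_m$. Then $\kappa_m\to0$ by (3.1), and $\mathcal I\le\int b^2v$ by Lemma 4(a). Applying (3.2) to the cubes $B_j\subset W_n$ gives $\liminf J(W_n)/N\ge i_m-\beta^2\kappa_m$ for every $m$. Thus, for every window $W_1$,
$$\liminf_n J(nW_1)/|nW_1|\ge\mathcal I. \tag{3.3}$$
The choice $W_1=C_1$ shows that $i_m\to\mathcal I$.

For the upper bound, take an open cube $Q\supset\overline{W_1}$ with integer side, and let $W'=Q\setminus\overline{W_1}$. By (3.2) and (3.1),
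$$J(nW_1)+J(nW')\le J(nQ)+o(n^d)=\mathcal I|Q|n^d+o(n^d).$$
Together with (3.3) for $W'$, this gives $J(W_n)/N\to\mathcal I$. Returning to (3.2),
$$\limsup_nN^{-1}E_0\Big(S_n-\sum_{j\le a_n}S_{B_j}\Big)^2\le\mathcal I-i_m+\beta^2\kappa_m, \tag{3.4}$$
and the right side tends to zero as $m\to\infty$.

*Step 2: the central limit theorem.* We follow Newman's argument [12]. Let $U_j=\exp(itS_{B_j}/\sqrt N)$. The real and imaginary parts of $U_j$ and of $U_1\cdots U_{j-1}$ are $|t|\beta/\sqrt N$-Lipschitz, and they depend on disjoint regions. Telescoping and Lemma 1(b) give
$$\Big|E_0\prod_jU_j-\prod_jE_0U_j\Big|\le\frac{4t^2\beta^2}{N}\,a_n\kappa(C_m)\le4t^2\beta^2\kappa_m .$$
The $S_{B_j}$ are centred and identically distributed, so $\prod_jE_0U_j\to e^{-t^2i_m/2}$. Using (3.4) and letting $m\to\infty$ proves (ii) for bounded $b$.

*Step 3: general directions and positivity.* Bounded functions are dense in $\mathcal H$, and Lemma 4(a) gives
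$$N^{-1}E_0\{S_n(b)-S_n(b')\}^2\le\|b-b'\|_{\mathcal H}^2\qquad\text{for all }n. \tag{3.5}$$
So the existence of the limit, its upper bound and (ii) extend to all $b\in\mathcal H$, and $\mathcal I$ is a continuous quadratic form on $\mathcal H$.

Suppose that $\mathcal I(b)=0$. Let $g$ be a bounded function of $X\cap C_m$, and let $G_n$ be the sum of its translates to the cubes $B_j$. Then $G_n$ is Lipschitz, so $\operatorname{Var}_0G_n\le CN$ by Lemma 1(a). Therefore
$$a_n\,|E_0[g\,S_{C_m}(b)]|=|\operatorname{Cov}_0(G_n,S_n(b))|=o(N).$$
It follows that $S_{C_m}(b)=0$ almost surely, for every $m$. Lemma 4(d) now gives $K_0K_{bv}\equiv0$.

*Step 4: the expansion.* Let $b'$ be bounded, and let $\psi_n$ be the point $t=N^{-1/2}$ of the path (A.2) that starts at $\varphi_0$ in the direction $b'$. Write $\ell(t)$ for the log-likelihood along this path. By Lemma 3 and Taylor's formula,
$$\ell_n(\psi_n)-\ell_n(\varphi_0)=\frac{S_n(b')}{\sqrt N}+\frac{\ell''(0)}{2N}+O\Big(\frac{\#X_n+N}{N^{3/2}}\Big).$$
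The variable $\ell''(0)$ has mean $-E_0S_n(b')^2$. It is Lipschitz, so its variance is $O(N)$. Hence the expansion in (iii) holds for $\psi_n$ and $b'$.

By dominated convergence, $\sqrt N\{\chi(\psi_n)-\chi(\varphi_0)\}\to b'\sqrt v$ in $L^2$. Lemma 4(b) then gives
$$\limsup_nE_0\Big(e^{\{\ell_n(\varphi_n)-\ell_n(\varphi_0)\}/2}-e^{\{\ell_n(\psi_n)-\ell_n(\varphi_0)\}/2}\Big)^2\le\tfrac14\|b-b'\|^2_{\mathcal H}.$$
Let $b'\to b$ and use (3.5). We find that
$$e^{\{\ell_n(\varphi_n)-\ell_n(\varphi_0)\}/2}-e^{\{N^{-1/2}S_n(b)-\mathcal I(b)/2\}/2}\to0$$
in probability. The second exponent is bounded in probability, so we may take logarithms. ∎

We return to parametric models, write $v_\theta=v_{\varphi_\theta}$, and add two local conditions.

**(H3)** On an open ball $U\subset\Theta$ centred at $\theta_0$, the map $\theta\mapsto\chi(\varphi_\theta)\in L^2$ is continuously differentiable. Its gradient is $b_\theta\sqrt{v_\theta}$, where $\sup_{\theta\in U}\int|b_\theta|^rv_\theta<\infty$ for some $r>\max(2,k)$.

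**(H4)** The $k$ functions $z\mapsto\partial_{\theta_j}K_\theta(z)^2$ are linearly independent at $\theta_0$.

In the usual case $b_\theta=\nabla_\theta\log\{\varphi_\theta/(1-\varphi_\theta)\}$. Define the matrix $\mathcal I_0$ by $u^\top\mathcal I_0u=\mathcal I(u^\top b_{\theta_0})$, and let $\Delta_n=N^{-1/2}\nabla\ell_n(\theta_0)$.

**Theorem 3.2.** *Assume (H1)–(H4). Then $\mathcal I_0$ is positive definite, and the following hold under $P_0$.*

*(i) $\sqrt N(\hat\theta_n-\theta_0)=\mathcal I_0^{-1}\Delta_n+o_{P_0}(1)$, and this converges in law to $\mathcal N(0,\mathcal I_0^{-1})$. The estimator is regular and attains the bound of Hájek's convolution theorem.*

*(ii) $2\{\ell_n(\hat\theta_n)-\ell_n(\theta_0)\}$ converges in law to a chi-square variable with $k$ degrees of freedom. Also, $2\{\ell_n(\hat\theta_n)-\ell_n(\hat\theta_n+u/\sqrt N)\}\to u^\top\mathcal I_0u$ in probability for each $u$, so $\mathcal I_0$ can be estimated consistently.*

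*(iii) If the prior has a density that is continuous and positive at $\theta_0$, the total variation distance between the posterior and $\mathcal N(\hat\theta_n,(N\mathcal I_0)^{-1})$ tends to zero in probability.*

*Proof.* By (H3) and Lemma 2, $\theta\mapsto\log p_\theta^W(\mathbf x)$ is continuously differentiable on $U$, with gradient $S_W^{\varphi_\theta}(b_\theta)$. Put $Z_n(u)=\exp\{\ell_n(\theta_0+u/\sqrt N)-\ell_n(\theta_0)\}$. Theorem 3.1 and (H4) show that $\mathcal I_0$ is positive definite, that $\Delta_n$ converges in law to $\mathcal N(0,\mathcal I_0)$, and that for each $u$
$$\log Z_n(u)=u^\top\Delta_n-\tfrac12u^\top\mathcal I_0u+o_{P_0}(1). \tag{3.6}$$
We make this uniform and control large $u$ by the method of Ibragimov and Has'minskii [6].

*Step 1: local tests.* The subspaces $\{u:K_0\,u^\top\nabla K_{\theta_0}=0\text{ on }C_m-C_m\}$ decrease with $m$. By (H4) they equal $\{0\}$ for some $m$. For this $m$ let $S=S_{C_m}(b_{\theta_0})$. By Lemma 4(d), $E_0[SS^\top]$ is invertible. So is $E_0[gS^\top]$, where $g=S\,\mathbf 1\{|S|\le M\}$ and $M$ is large.

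Write $p_\theta=p_\theta^{C_m}$. As $\theta\to\theta_0$, the function
$$|\theta-\theta_0|^{-1}\big\{\sqrt{p_\theta}-\sqrt{p_{\theta_0}}-\tfrac12(\theta-\theta_0)^\top S\sqrt{p_{\theta_0}}\big\}$$
tends to zero pointwise. It is bounded in $L^2$ by Lemma 4(b), so it also tends to zero weakly. Hence
$$E_\theta g-E_0g=2\int g\sqrt{p_{\theta_0}}\,(\sqrt{p_\theta}-\sqrt{p_{\theta_0}})+\int g\,(\sqrt{p_\theta}-\sqrt{p_{\theta_0}})^2=E_0[gS^\top](\theta-\theta_0)+o(|\theta-\theta_0|).$$
Choose $\varepsilon>0$ so that the ball $|\theta-\theta_0|\le2\varepsilon$ lies in $U$ and $|E_\theta g-E_0g|\ge c|\theta-\theta_0|$ on it.

Let $\theta=\theta_0+u/\sqrt N$ lie in this ball, and let $G_n$ be the sum of the translates of $g$ to the cubes $B_j$. Then $|E_\theta G_n-E_0G_n|\ge c\sqrt N|u|$. Let $A$ be the event that $|G_n-E_0G_n|$ is at least half of $|E_\theta G_n-E_0G_n|$. Lemma 1(a), applied to each coordinate, gives $P_0(A)+P_\theta(A^c)\le Ce^{-c|u|^2}$. By the Cauchy–Schwarz inequality,
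$$E_0Z_n(u)^{1/2}\le P_0(A)^{1/2}+P_\theta(A^c)^{1/2}\le Ce^{-c|u|^2},\qquad|u|\le2\varepsilon\sqrt N. \tag{3.7}$$

*Step 2: suprema.* Fix $q$ with $\max(2,k)<q<r$, and let $Y_n=Z_n^{1/q}$. For $|u|\le2\varepsilon\sqrt N$, (3.7) and Jensen's inequality give $E_0Y_n(u)\le Ce^{-c|u|^2}$. Lemma 4(c) gives
$$E_0|\nabla Y_n(u)|^q=q^{-q}\,E_\theta\big|N^{-1/2}\nabla\ell_n(\theta)\big|^q\le C. \tag{3.8}$$
Let $Q$ be a unit lattice cube that meets the ball $|u|\le\varepsilon\sqrt N$, and put $\gamma=1-k/q$. Morrey's inequality states that
$$|Y_n(u)-Y_n(u')|\le C|u-u'|^\gamma\|\nabla Y_n\|_{L^q(Q)},\qquad u,u'\in Q. \tag{3.9}$$
Averaging over $u'$ in a subcube of side $s\le1$ that contains $u$, we get
$$\sup_QY_n\le s^{-k}\int_QY_n+Cs^\gamma\|\nabla Y_n\|_{L^q(Q)}.$$
Taking expectations and optimizing over $s$ gives, for large $n$,
$$E_0\sup_QY_n\le Ce^{-c\operatorname{dist}(0,Q)^2}. \tag{3.10}$$

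*Step 3: conclusion.* Let $\hat u_n=\sqrt N(\hat\theta_n-\theta_0)$. By Corollary 1, eventually $|\hat u_n|\le\varepsilon\sqrt N$. Since $Y_n(\hat u_n)\ge1$, summing (3.10) over distant cubes shows that $\hat u_n$ is bounded in probability.

By (3.8) and (3.9), $Y_n$ is stochastically equicontinuous on compact sets. So (3.6) holds uniformly on compact sets. Comparing its values at $\hat u_n$ and at $\mathcal I_0^{-1}\Delta_n$ gives $\hat u_n=\mathcal I_0^{-1}\Delta_n+o_{P_0}(1)$. Regularity and efficiency follow from (3.6), Le Cam's third lemma and the convolution theorem [20, Chapters 6–8]. Substitution in (3.6) gives (ii).

For (iii), let $\pi$ be the prior density, and reduce $\varepsilon$ so that $\pi$ is bounded on $|\theta-\theta_0|\le\varepsilon$. The posterior density of $u$ is proportional to $Z_n(u)\pi(\theta_0+u/\sqrt N)$. By Theorem 2.1, the integral of this function over $|u|>\varepsilon\sqrt N$ is eventually at most $N^{k/2}e^{-cN}$. Its integral over $M\le|u|\le\varepsilon\sqrt N$ is at most $C(\sum_Q\sup_QY_n)^q$, where the sum runs over the cubes meeting that region. By (3.10) this is small in probability for large $M$, uniformly in $n$. On $|u|\le M$ we use (3.6). Thus
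$$\int\Big|Z_n(u)\pi(\theta_0+u/\sqrt N)-\pi(\theta_0)e^{u^\top\Delta_n-u^\top\mathcal I_0u/2}\Big|\,du\to0$$
in probability. Normalizing and using (i) proves (iii). ∎

In practice the intensity is usually estimated by $\#X_n/N$, as in [8]. We can now say when this loses information.

**Corollary 2.** *Assume (H1)–(H4), and suppose that $K_0\neq0$ on a dense set. Let $\rho(\theta)=\int\varphi_\theta$. The asymptotic variance of $\rho(\hat\theta_n)$ is at most that of $\#X_n/N$. They are equal if and only if $\varphi_0(1-\varphi_0)$ is a linear combination of the derivatives $\partial_{\theta_j}\varphi_\theta$ at $\theta_0$.*

*Proof.* We have $\operatorname{Var}_0\#X_n=N\int v+\kappa(W_n)$. Lemma 4(a) and (d), with $b=1$, give
$$E_0\{S_n(1)-(\#X_n-\rho_0N)\}^2\le\kappa(W_n)=o(N).$$
By Lemma 4(d) again, the bilinear form associated with $\mathcal I$ satisfies $\mathcal I(b,1)=\int bv$. In particular $\nabla\rho(\theta_0)=\mathcal I(b_{\theta_0},1)$. The difference between the two asymptotic variances is therefore
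$$\int v-\nabla\rho(\theta_0)^\top\mathcal I_0^{-1}\nabla\rho(\theta_0)=\min_u\mathcal I(1-u^\top b_{\theta_0}).$$
By Theorem 3.1(i), this vanishes exactly when $v=u^\top b_{\theta_0}v$ for some $u$. ∎

### 3.2 The standard families: limit distributions

**Theorem 3.3.** *Consider the power exponential, Whittle–Matérn or Cauchy family in any dimension, with $\nu$ known or unknown. Let $\Theta$ be compact and let $\theta_0$ be an interior point. Then all the conclusions of Theorem 3.2 hold.*

*Proof.* Conditions (H1) and (H2) were checked in Section 2.3. Since $\tau_0<1$, we have $|b_\theta|\le C|\nabla\log\varphi_\theta|$ on a small ball $U$. By dominated convergence, (H3) follows if, for every $r\geq2$,
$$\int\sup_{\theta\in U}\,(1+|\nabla\log\varphi_\theta|^r)\,\varphi_\theta<\infty .$$
For the power exponential family, $|\nabla\log\varphi_\theta|\le C(1+|\xi|)^C$ and $\varphi_\theta\le Ce^{-c|\xi|^c}$. For the Whittle–Matérn family, $|\nabla\log\varphi_\theta|\le C\log(2+|\xi|)$ and $\varphi_\theta\le C(1+|\xi|)^{-d-c}$. For the Cauchy family with $\nu_1\le\nu\le\nu_2$, Jensen's inequality bounds the integrand by
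$$C\int_0^\infty\big(1+|\log s|+|\xi|^2/s\big)^r\,(s^{\nu_1-1}+s^{\nu_2-1})\,e^{-s-c|\xi|^2/s}\,ds,$$
which is integrable in $\xi$.

In each family $K_0\ne0$ on a dense set. So (H4) is equivalent to linear independence of the derivatives of $\log\varphi_\theta$. With $t=\alpha|\xi|$, these span the same space as $1,\,t^\nu,\,t^\nu\log t$ in the power exponential case, and as $1,\,(1+t^2)^{-1},\,\log(1+t^2)$ in the Whittle–Matérn case. In the Cauchy case the second computation applies to $\log K_\theta$. ∎

By the same lists of functions, Corollary 2 shows that $\#X_n/N$ is strictly less efficient than maximum likelihood in the Gaussian, power exponential and Whittle–Matérn families. The one exception is the Whittle–Matérn model with $d=1$ and $\nu=1/2$, which is the exponential kernel on the line.

## 4 Discussion

The results show that the exact likelihood of a stationary DPP obeys the classical large sample theory. In particular, no regular minimum contrast or composite likelihood estimator has a smaller asymptotic variance. The information $\mathcal I_0$ is identified as a limit and can be estimated from the data, but we have no closed form for it. Its upper bound $\int b^2\varphi_0(1-\varphi_0)$ is the information that would be carried by independent Bernoulli variables with means $\varphi_0(\xi)$, one for each frequency.

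Three limit laws are not obtained here. For the range of the Bessel family, (H3) fails and we prove only consistency. The same is true at a boundary point $\tau_0=1$. Finally, Theorem 2.2 is not precise enough to give the limit law of the maximizer of $\tilde\ell_n$, for which edge effects may matter.

## Appendix A: Lemmas 1, 2 and 3

The first lemma collects two known facts.

**Lemma 1.** *Let $X$ have law $P_\varphi$ and intensity $\rho$.*

*(a) If $F$ is a 1-Lipschitz function of $X\cap W$ and $\mu=\rho|W|$, then, with absolute constants,*
$$P_\varphi(|F-E_\varphi F|\ge s)\le C\exp\{-cs^2/(s+\mu)\},\qquad s>0 .$$
*In particular $\|F-E_\varphi F\|_q\le C_q(1+\mu)^{1/2}$ for every finite $q$.*

*(b) Let $A$ and $B$ be disjoint bounded sets. If $F$ and $G$ are 1-Lipschitz functions of $X\cap A$ and $X\cap B$ respectively, then*
$$|\operatorname{Cov}(F,G)|\le\int_A\int_BK_\varphi(x-y)^2\,dy\,dx .$$

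*Proof.* Part (a) is the inequality of Pemantle and Peres [13, Section 3] for determinantal processes with a finite mean number of points.

Part (b) is in [14], and we recall the argument. The process is negatively associated [10, Theorem 3.7] (see also [5]): increasing functions of disjoint regions have nonpositive covariance. Let $N_A,N_B$ be the numbers of points in $A$ and $B$. The functions $N_A\pm F$ and $N_B\pm G$ are increasing and square integrable. Adding the two inequalities with equal signs gives $\operatorname{Cov}(F,G)\le-\operatorname{Cov}(N_A,N_B)$, which is the stated integral. Now replace $G$ by $-G$. ∎

**Lemma 2.** *Let $W$ be a window.*

*(a) For $\varphi\in\mathcal F$, all eigenvalues of $T_W(\varphi)$ lie in $(0,1)$, $L$ has a continuous kernel, and $p_\varphi^W(\mathbf x)>0$ for every finite set $\mathbf x\subset W$. For fixed $\mathbf x$, the right side of (2.2) is a smooth function of $\varphi$ on an $L^1$ neighbourhood of $\mathcal F\cup\{0\}$.*

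*(b) If $\varphi\le\psi$ belong to $\mathcal F$ and $0<\eta<1$, then*
$$p^W_\varphi(\mathbf x)\le(1-\eta)^{-\#\mathbf x}\,\exp\big\{|W|\,\|\psi-\varphi\|_1/\eta\big\}\;p^W_{(1-\eta)\psi}(\mathbf x).$$

*Proof.* (a) If $f\in L^2(W)$ is not zero, then $\hat f$ is analytic and hence nonzero almost everywhere. So $0<\int\varphi|\hat f|^2<\|f\|^2$. As $T$ is compact, $R=(I-T)^{-1}$ is bounded. From $L=T+TRT$ we get
$$L(x,y)=K_\varphi(x-y)+\big\langle K_\varphi(x-\cdot),\,R\,K_\varphi(\cdot-y)\big\rangle_{L^2(W)} . \tag{A.1}$$
This kernel is continuous on $\overline W\times\overline W$. It depends smoothly on $\varphi\in L^1$ in the supremum norm, as long as $I-T$ is invertible. The factor $\det(I-T)$ is smooth because $\varphi\mapsto T$ is linear and bounded in trace norm.

An inequality between operators with continuous kernels implies the same inequality between their matrices at points of $W$, as one sees by approximating point masses. We use this repeatedly. Here it gives $L[\mathbf x]\succeq T[\mathbf x]$. The matrix $T[\mathbf x]$ is positive definite, because a nontrivial trigonometric sum vanishes only on a null set.

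(b) Deleting each point independently with probability $\eta$ turns $P_\varphi$ into $P_{(1-\eta)\varphi}$. Considering the event that no point in $W$ is deleted, we obtain
$$p^W_{(1-\eta)\varphi}(\mathbf x)\ge(1-\eta)^{\#\mathbf x}\,p^W_\varphi(\mathbf x)$$
almost everywhere, and then everywhere by continuity.

Let $T_0=(1-\eta)T_W(\varphi)$ and $T_1=(1-\eta)T_W(\psi)$. By (2.1), $T_0\preceq T_1\preceq(1-\eta)I$. The corresponding operators $L_j=(I-T_j)^{-1}-I$ satisfy $L_0\preceq L_1$, so $\det L_0[\mathbf x]\le\det L_1[\mathbf x]$. Finally, with $T_t=(1-t)T_0+tT_1$,
$$\log\frac{\det(I-T_0)}{\det(I-T_1)}=\int_0^1\operatorname{tr}\{(I-T_t)^{-1}(T_1-T_0)\}\,dt\le|W|\,\|\psi-\varphi\|_1/\eta .\qquad∎$$

The next lemma is the infinitesimal form of (2.1). Its Lipschitz constants depend neither on $\varphi$ nor on $W$.

**Lemma 3.** *Let $\varphi\in\mathcal F$, let $b$ be even with $|b|\le\beta$, and put*
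$$\varphi_t=\frac{\varphi e^{tb}}{1-\varphi+\varphi e^{tb}},\qquad\ell(t)=\log p^W_{\varphi_t}(\mathbf x). \tag{A.2}$$
*Then $\ell'(0)=S^\varphi_W(b)$ is $\beta$-Lipschitz and $\ell''(0)$ is $5\beta^2$-Lipschitz. For $|t|\le1$ and $j=1,2,3$,*
$$|\ell^{(j)}(t)|\le C(\#\mathbf x+|W|), \tag{A.3}$$
*where $C$ depends only on $\beta$ and $\int\varphi$. Moreover $E_\varphi\ell''(0)=-E_\varphi\ell'(0)^2$, and*
$$\frac d{dt}E_{\varphi_t}G\,\Big|_{t=0}=E_\varphi[G\,S_W^\varphi(b)] \tag{A.4}$$
*whenever $|G(\mathbf x)|$ is bounded by a polynomial in $\#\mathbf x$.*

*Proof.* Let $v_t=\varphi_t(1-\varphi_t)$. The first three derivatives of $\varphi_t$ are $bv_t$, $b^2(1-2\varphi_t)v_t$ and $b^3(1-6v_t)v_t$. Thus $|\varphi_t^{(j)}|\le\beta^jv_t$. Also $e^{-\beta|t|}v_0\le v_t\le e^{\beta|t|}v_0$, and the path is smooth in $L^1$.

Fix $t$, and put $T=T_W(\varphi_t)$, $R=(I-T)^{-1}$ and $D=T(I-T)$. Restricting a function to $W$ does not increase its norm, so $T^2\preceq T_W(\varphi_t^2)$. Hence
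$$T_W(v_t)\preceq D. \tag{A.5}$$
By (2.1), $-\beta^jD\preceq T^{(j)}\preceq\beta^jD$. So $T^{(j)}=D^{1/2}A_jD^{1/2}$, with $A_j$ self-adjoint and $\|A_j\|\le\beta^j$.

Now differentiate $L=R-I$, using $RD^{1/2}=L^{1/2}$ and $D^{1/2}RD^{1/2}=T$:
$$\begin{aligned}L'&=L^{1/2}A_1L^{1/2},\\ L''&=L^{1/2}(A_2+2A_1TA_1)L^{1/2},\\ L'''&=L^{1/2}(A_3+3A_1TA_2+3A_2TA_1+6A_1TA_1TA_1)L^{1/2}.\end{aligned}$$
Therefore $\pm L^{(j)}\preceq c_j\beta^jL$, with $(c_1,c_2,c_3)=(1,3,13)$.

Order the points of $\mathbf x$, let $L[\mathbf x]=\Gamma\Gamma^\top$ with $\Gamma$ lower triangular, and put $M_j=\Gamma^{-1}L^{(j)}[\mathbf x]\,\Gamma^{-\top}$. Then $\|M_j\|\le c_j\beta^j$. The first three derivatives of $\log\det L[\mathbf x]$ are
$$\operatorname{tr}M_1,\qquad\operatorname{tr}(M_2-M_1^2),\qquad\operatorname{tr}(M_3-3M_1M_2+2M_1^3),$$
and each is bounded by $C\,\#\mathbf x$.

When a point is appended to $\mathbf x$, triangularity of $\Gamma$ means that $M_j$ keeps its entries and gains one row and one column. So $\operatorname{tr}M_1$ changes by at most $\beta$, $\operatorname{tr}M_2$ by at most $3\beta^2$, and $\operatorname{tr}M_1^2$ by at most $2\beta^2$.

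The derivatives of $\log\det(I-T)$ do not depend on $\mathbf x$. They are finite sums of traces of products of operators $TA_j$, so they are bounded by $C\operatorname{tr}T\le C|W|$. This proves the Lipschitz bounds and (A.3).

By (A.3), $p^W_{\varphi_t}\le p^W_\varphi\,e^{C(\#\mathbf x+|W|)}$ for $|t|\le1$. The number of points in $W$ is a sum of independent Bernoulli variables with finite mean, so it has all exponential moments. We may therefore differentiate under the integral sign, which gives the last two assertions. ∎

## Appendix B: Proof of Theorem 2.1

*Tests.* By i), the closure $\overline{\mathcal A}\subset\mathcal F\cup\{0\}$ is compact in $L^1$. Let $\varphi_*\in\overline{\mathcal A}$. By ii) and stationarity, there are $m$, $\gamma>0$ and an event $A$ depending on $X\cap C_m$ such that $P_{\varphi_*}(A)=P_0(A)+3\gamma$. By Lemma 2(a) and Scheffé's lemma, there is $s_*>0$ such that $P_\psi(A)\ge P_0(A)+2\gamma$ for all $\psi\in\mathcal F$ with $\|\psi-\varphi_*\|_1\le2s_*$.

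Count the cubes $B_j$ in which the translate of $A$ occurs, and reject $P_0$ if the count exceeds $a_n(P_0(A)+\gamma)$. The count is 1-Lipschitz. By Lemma 1(a), both error probabilities are at most $Ce^{-cN}$, uniformly over these $\psi$.

Cover $\overline{\mathcal A}$ by finitely many of the balls of radius $s_*$. Let $s$ be the smallest radius and $\phi_n$ the maximum of the corresponding tests. For some $c_0>0$,
$$E_0\phi_n\le Ce^{-c_0N},\qquad E_\psi(1-\phi_n)\le Ce^{-c_0N} \tag{B.1}$$
for all $\psi\in\mathcal F$ within $L^1$ distance $s$ of $\mathcal A$.

*Domination.* Let $0<\eta<1/2$. Take a net $\{\psi_i\}$ of precision $\eta^2$, and keep only the elements that are used by some $\varphi\in\mathcal A$. The function $\psi_i'=(1-\eta)\psi_i$ is within distance $C\eta$ of $\mathcal A$, where $C$ does not depend on $\eta$. Choose $\eta$ so small that $C\eta\le s$ and $(4\rho_0+1)\eta\le c_0/3$.

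On the event $\#X_n\le2\rho_0N$, Lemma 2(b) and the bound $(1-\eta)^{-1}\le e^{2\eta}$ give
$$\sup_{\varphi\in\mathcal A}e^{\ell_n(\varphi)-\ell_n(\varphi_0)}\le e^{c_0N/3}\sum_ie^{\ell_n(\psi_i')-\ell_n(\varphi_0)} .$$
By Markov's inequality, the probability that the left side exceeds $e^{-c_0N/3}$ is at most
$$P_0(\#X_n>2\rho_0N)+E_0\phi_n+e^{2c_0N/3}\sum_iE_{\psi_i'}(1-\phi_n).$$
By Lemma 1(a) and (B.1), this is at most $Ce^{-cN}$. The Borel–Cantelli lemma completes the proof. ∎

## Appendix C: Proof of Theorem 2.2

*The deterministic term.* Write $T(g)=T_{W_n}(g)$. For bounded integrable $g$ and $h$, the operator $T(gh)-T(g)T(h)$ has kernel $\int_{W_n^c}K_g(x-z)K_h(z-y)\,dz$. It is a product of two operators whose squared Hilbert–Schmidt norms are $o(N)$, as in (3.1). Its trace norm is therefore $o(N)$.

By induction, $N^{-1}\operatorname{tr}T(\varphi)^j\to\int\varphi^j$ for every $j$. Summing the logarithmic series gives Szegő's limit
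$$N^{-1}\log\det\{I-T(\varphi)\}\to\int\log(1-\varphi).$$
Both sides are Lipschitz functions of $\varphi\in\mathcal M$ for the $L^1$ norm, with constant $1/\delta$. So the convergence is uniform on $\mathcal M$.

*The random term.* Let $F_\varphi(\mathbf x)=\log\det\tilde L[\mathbf x]-\log\det L[\mathbf x]$. The inverse of a compression of a positive operator is dominated by the compression of its inverse. With (2.1), this gives
$$T(\varphi)\preceq L\preceq\tilde L\preceq\delta^{-1}T(\varphi).$$
Appending a point to form $\mathbf x'$ multiplies $\det L[\mathbf x]$ by the minimum of $a^\top L[\mathbf x']a$ over vectors $a$ with last coordinate 1. The same holds for $\tilde L$. Hence $F_\varphi$ is nonnegative and $\log(1/\delta)$-Lipschitz.

Fix $s>0$, and let $\mathbf y$ be a largest subset of $X_n$ whose points are at mutual distances at least $s$. The number $\#X_n-\#\mathbf y$ is a 1-Lipschitz function of $X_n$. It is at most the number of pairs closer than $s$, whose mean is at most $Cs^dN$. By Lemma 1(a) and the Borel–Cantelli lemma, almost surely for large $n$,
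$$F_\varphi(X_n)\le F_\varphi(\mathbf y)+Cs^dN\qquad\text{for all }\varphi\in\mathcal M, \tag{C.1}$$
where $C$ does not depend on $s$.

We bound $L[\mathbf y]$ from below by Ingham's device [7]. Take a smooth real function $f\not\equiv0$ supported in the ball of radius $s/3$, and put $g(\xi)=(1-|\xi|^2/M^2)|\hat f(\xi)|^2$, with $M$ so large that $\int g>0$. Then $K_g(z)=0$ for $|z|\ge s$, so $T(g)[\mathbf y]=(\int g)I$. Also $g\le C_s\varphi$ for all $\varphi\in\mathcal M$. Hence $L[\mathbf y]\succeq c_sI$, and
$$F_\varphi(\mathbf y)\le\operatorname{tr}\{L[\mathbf y]^{-1}(\tilde L-L)[\mathbf y]\}\le c_s^{-1}\sum_{z\in\mathbf y}(\tilde L-L)(z,z). \tag{C.2}$$

By (A.1),
$$L(z,z)=\int\varphi+\sup_{f\in L^2(W_n)}\Big\{2\langle f,K_\varphi(\cdot-z)\rangle-\int(1-\varphi)|\hat f|^2\Big\}.$$
The same expression with $L^2(\mathbb R^d)$ in place of $L^2(W_n)$ equals $\int\varphi/(1-\varphi)=\tilde L(z,z)$. Let $e_h(\varphi)$ be the difference between the two when the window is the ball of radius $h$ centred at $z$. It is continuous in $\varphi\in\mathcal M$ and decreases to zero as $h\to\infty$. By Dini's theorem the convergence is uniform on $\mathcal M$.

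The set $\mathbf y$ has at most $C_sN$ points. Those at distance more than $h$ from $\partial W_n$ each contribute at most $e_h(\varphi)$ to the sum in (C.2). By separation there are $o(N)$ other points, and each contributes at most $\delta^{-1}\int\varphi$. Letting $n\to\infty$ and then $h\to\infty$, we get $\sup_{\mathcal M}F_\varphi(\mathbf y)=o(N)$. Finally let $s\to0$ along a sequence in (C.1). ∎

## Appendix D: Bounds on the score and on the Hellinger distance

Write $H^2(\varphi,\psi)=\int\big(\sqrt{p^W_\varphi}-\sqrt{p^W_\psi}\big)^2$. Hellinger bounds in terms of eigenvalues and eigenfunctions were given by Baraud [1]. We need a bound in terms of the spectral densities. The doubling of the space used below is familiar from the theory of quasi-free states [16].

**Lemma 4.** *Let $\varphi,\psi\in\mathcal F$ and $b\in\mathcal H_\varphi$, and write $S_W=S_W^\varphi(b)$.*

*(a) $E_\varphi S_W=0$ and $E_\varphi S_W^2\le|W|\int b^2v_\varphi$. If $A\subset W$ is a window, then $S_A=E_\varphi[S_W\mid X\cap A]$.*

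*(b) $H^2(\varphi,\psi)\le\frac14|W|\,\|\chi(\varphi)-\chi(\psi)\|_2^2$.*

*(c) If $2\le q<r$ and $|W|\ge1$, then $\|S_W\|_{L^q(P_\varphi)}\le C|W|^{1/2}\big(\int|b|^rv_\varphi\big)^{1/r}$. Here $C$ depends only on $q$, $r$ and an upper bound for $\int\varphi$.*

*(d) $E_\varphi[\#(X\cap W)\,S_W]=|W|\int bv_\varphi$. If $S_W=0$ almost surely, then $K_\varphi K_{bv_\varphi}=0$ on $W-W$.*

*Proof.* (a) First let $b$ be bounded, and let $\varphi_t$ be the path (A.2). In this proof a bar marks the operators attached to $\varphi_t$, and unmarked operators belong to $\varphi$. Let
$$a=\int\sqrt{p^W_\varphi\,p^W_{\varphi_t}}=1-\tfrac12H^2(\varphi,\varphi_t).$$

By Mercer's theorem, $L(x,y)=\langle\lambda_x,\lambda_y\rangle$, where $\lambda_x=L^{1/2}(x,\cdot)$ depends continuously on $x$. Define $\bar\lambda_x$ in the same way. The Cauchy–Schwarz inequality for exterior products gives
$$\big|\det(\langle\lambda_x,\bar\lambda_y\rangle)_{x,y\in\mathbf x}\big|\le\big(\det L[\mathbf x]\,\det\bar L[\mathbf x]\big)^{1/2}.$$
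The function $\langle\lambda_x,\bar\lambda_y\rangle$ is the continuous kernel of the trace class operator $L^{1/2}\bar L^{1/2}$. Integrating over $\mathbf x$ and using Fredholm's expansion, we obtain
$$a\ge\big|\det\{(I-T)^{1/2}(I+L^{1/2}\bar L^{1/2})(I-\bar T)^{1/2}\}\big|=|\det(V^*\bar V)| ,$$
where $Vf=(T^{1/2}f,(I-T)^{1/2}f)$ is an isometry from $L^2(W)$ into $L^2(W)\oplus L^2(W)$.

Put $Y=(I-VV^*)\bar V=(I-VV^*)(\bar V-V)$, which is a contraction. Then
$$|\det(V^*\bar V)|^2=\det(I-Y^*Y)\ge1-\|Y\|_{HS}^2,$$
and so $1-a^2\le\|V-\bar V\|_{HS}^2$.

Let $(\mu_i,e_i)$ and $(\bar\mu_j,\bar e_j)$ be the eigenpairs of $T$ and $\bar T$. Computing the norm in these two bases gives
$$\|V-\bar V\|_{HS}^2=\sum_{i,j}\langle e_i,\bar e_j\rangle^2\Big\{(\sqrt{\mu_i}-\sqrt{\bar\mu_j})^2+(\sqrt{1-\mu_i}-\sqrt{1-\bar\mu_j})^2\Big\}.$$
Let $g=\varphi-\varphi_t$. We use the inequality $(\sqrt x-\sqrt y)^2\le\frac18(x-y)^2(1/x+1/y)$ and the identity $(\mu_i-\bar\mu_j)\langle e_i,\bar e_j\rangle=\langle e_i,T_W(g)\bar e_j\rangle$. With $D=T(I-T)$, they give
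$$\|V-\bar V\|_{HS}^2\le\tfrac18\|T_W(g)D^{-1/2}\|_{HS}^2+\tfrac18\|T_W(g)\bar D^{-1/2}\|_{HS}^2 .$$

The function $g$ vanishes wherever $v_\varphi$ does, and we read $0/0$ as $0$. We have $T_W(g)=Q_2^*Q_1$, where $Q_1f=\sqrt{v_\varphi}\,\hat f$ and $Q_2f=g\hat f/\sqrt{v_\varphi}$. By (A.5), $Q_1D^{-1/2}$ extends to a contraction. Also $\|Q_2\|_{HS}^2=|W|\int g^2/v_\varphi$. The same argument applies to $\bar D$. Since $1-a^2=H^2-H^4/4$, we conclude that
$$H^2(\varphi,\varphi_t)-\tfrac14H^4(\varphi,\varphi_t)\le\frac{|W|}8\int(\varphi-\varphi_t)^2\Big(\frac1{v_\varphi}+\frac1{v_{\varphi_t}}\Big).$$
Divide by $t^2$ and let $t\to0$. The right side tends to $\frac14|W|\int b^2v_\varphi$ by dominated convergence. By Fatou's lemma, the lower limit of the left side is at least $\frac14E_\varphi S_W^2$. This proves the bound.

The two identities in (a) follow from (A.4). For the first take $G=1$. For the second take a bounded function $G$ of $X\cap A$ and apply (A.4) in both windows.

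For general $b$, take bounded $b_j\to b$ in $\mathcal H_\varphi$. Then $b_jv_\varphi\to bv_\varphi$ in $L^1$, so the scores converge pointwise by Lemma 2(a). They form a Cauchy sequence in $L^2(P_\varphi)$ by the bound just proved. All three assertions pass to the limit.

(b) Let $h=\chi(\psi)-\chi(\varphi)$ and $\psi_t=\sin^2\{(\chi(\varphi)+th)/2\}$ for $0\le t\le1$. This path lies in $\mathcal F$ and is continuously differentiable in $L^1$. Its derivative is $h\sqrt{v_{\psi_t}}=b_tv_{\psi_t}$, where $\int b_t^2v_{\psi_t}\le\|h\|_2^2$. Pointwise,
$$\sqrt{p^W_\psi}-\sqrt{p^W_\varphi}=\frac12\int_0^1S_W^{\psi_t}(b_t)\sqrt{p^W_{\psi_t}}\,dt .$$
Minkowski's inequality and (a) give the result.

(c) Consider the linear map $b\mapsto|W|^{-1/2}S^\varphi_W(b)$. By (a), it has norm at most 1 from $L^2(v_\varphi\,d\xi)$ to $L^2(P_\varphi)$. By Lemmas 3 and 1(a), it has norm at most $C_s$ from $L^\infty(v_\varphi\,d\xi)$ to $L^s(P_\varphi)$, for every finite $s$. Here the domains are taken over the σ-field of symmetric sets. By the Riesz–Thorin theorem the map is bounded from $L^r$ to $L^{q'}$, where $1/q'=1/r+(1-2/r)/s$. For large $s$ we have $q'\ge q$.

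(d) The first two correlation functions are $K_\varphi(0)$ and $K_\varphi(0)^2-K_\varphi(x-y)^2$. Put $\dot K=K_{bv_\varphi}$. For bounded $b$ and bounded $f$, (A.4) gives $E_\varphi[\#(X\cap W)\,S_W]=|W|\dot K(0)$ and
$$E_\varphi\Big[S_W\sum_{x\ne y\in X\cap W}f(x,y)\Big]=2\int_W\int_Wf(x,y)\big\{K_\varphi(0)\dot K(0)-(K_\varphi\dot K)(x-y)\big\}\,dx\,dy .$$
By (a), both identities extend to all $b\in\mathcal H_\varphi$. If $S_W=0$, the first gives $\dot K(0)=0$. The second then gives $K_\varphi\dot K=0$ on $W-W$. ∎
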